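# Screening equations and the spectrum of affine Gaudin models

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

1\. Introduction

**Chapter 1. The Miura operator.** 2. A toy example. 3. The general case.

**Chapter 2. Hypergeometric Hamiltonians.** 4. Opers and residues. 5. Polynomial densities.

**Chapter 3. Conserved densities.** 6. Symbols. 7. The anomaly equation.

**Chapter 4. Duality.** 8. Main theorems.

## §1. Introduction

Feigin, Frenkel and Reshetikhin [FFR] described the eigenvalues of the Gaudin model of a simple Lie algebra by opers for the Langlands dual algebra. Their proof rests on the Feigin–Frenkel isomorphism [FF1]. Feigin and Frenkel [FF2] conjectured that the same duality governs the Gaudin model of an affine algebra $\hat{\mathfrak g}$. For the local Hamiltonians, the conjecture was made precise by Lacroix, Vicedo and Young [LVY1]. Put modules of levels $k_i$ at points $z_i$, and let $P(z)=\prod(z-z_i)^{k_i}$. Each exponent $r$ should have a density $S_r(z)$ such that
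$$\Big(\int_\gamma P^{-r/h^\vee}S_r(z)\,dz\Big)\,\omega=\Big(\int_\gamma P^{-r/h^\vee}v_r(u)\,dz\Big)\,\omega \tag{1.1}$$
for every twisted cycle $\gamma$ and every Bethe vector $\omega$. Here $u$ is the Miura oper of $\omega$, and $v_r$ is the Drinfeld–Sokolov density of the dual affine algebra.

We prove this conjecture on the spectrum for every untwisted affine algebra, every exponent and any number of Bethe roots. We obtain two stronger statements.

(A) Formula (1.1) holds for all highest weights and levels, and also with a shift of argument. Moreover, *every* joint eigenvalue is given by the periods of an oper that is regular in $\mathbb C\setminus\{z_i\}$, whether or not it comes from a Bethe vector (Theorem 8.2).

(B) There is an affine Feigin–Frenkel isomorphism. The Harish-Chandra projection identifies the space of all densities whose integrals commute with the quadratic Hamiltonians, modulo trivial ones, with the span of the $v_r$. These densities are automatically local (Theorem 8.1). Hence (A) does not depend on how the Hamiltonians are constructed.

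Our problem has a parallel in the observation of Ginzburg and Schechtman [GS] that a screening operator is a cocycle. It is invariant up to a twisted de Rham differential,
$$[X,S(z)]=D\,S(X;z),\qquad D=\partial_z-s\,P'/P, \tag{1.2}$$
so that its integrals over twisted cycles are strictly invariant. Equations of this form appear on both sides of the duality. On the dual side, $v_r$ is invariant up to $D$ under Bäcklund transformations. This kills the residues of a certain operator-valued form, and with them its poles in the parameters. On the Gaudin side, we take $X$ to be a quadratic Hamiltonian and find all solutions $S$. As in [GS, 11.8], identities are proved for generic parameters and extended by continuity.

Beyond $r=1$, formula (1.1) was proved in [LVY2] for $\widehat{\mathfrak{sl}}_M$, $r=2$ and at most one Bethe root. The quartic density for $\widehat{\mathfrak{sl}}_2$ was found in [KLT], [FY]. For related conjectures and computations for $\widehat{\mathfrak{sl}}_2$, see [KL], [LM].

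Several tools are borrowed. The count of critical points in 3.7 is Varchenko's [V]. The induction in 4.3 uses the reproduction procedure of [MV], [Fr]. The trace in 7.1 is the usual Tate cocycle. Equation 7.5(a) is that of Dubrovin's twisted periods, whose polynomial solutions were studied in [FS].

# Chapter 1. The Miura operator

## §2. A toy example

**2.1.** The ground field is $\mathbb C$. Consider $\mathfrak{sl}_2$, with positive root $\alpha$ and Casimir tensor $\Omega$, and three weights $\lambda,\chi,\nu$. Put the Verma module $M(\lambda)$ at $z_1$, and a *test module* $M(\varepsilon\nu)$ at a variable point $z$. Set $\tau=(z-z_1)^{-1}$. In the basis $v\otimes fv_\lambda$, $fv\otimes v_\lambda$, the Hamiltonian $\chi\otimes1+\tau\Omega$ has the matrix
$$\begin{pmatrix}\varepsilon(\nu,\chi+\tau\lambda-\tau\alpha)&\varepsilon\tau(\nu,\alpha)\\ \tau(\alpha,\lambda)&-(\alpha,\chi+\tau\lambda)+O(\varepsilon)\end{pmatrix}.$$
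Its small eigenvalue is $\varepsilon(\nu,u(z))+O(\varepsilon^2)$, where
$$u(z)=\chi+\frac{\lambda}{z-z_1}-\frac{\alpha}{z-w},\qquad w=z_1-\frac{(\alpha,\lambda)}{(\alpha,\chi)}.$$
The number $w$ is the Bethe root. Thus first order perturbation theory recovers the Miura oper from a quadratic Hamiltonian.

## §3. The general case

**3.1.** Let $\mathfrak g$ be a simple Lie algebra with Cartan subalgebra $\mathfrak h$. Long roots have square length $2$, so that $\sum_{\alpha>0}\alpha(\xi)\alpha=h^\vee\xi$ for $\xi\in\mathfrak h$. Let
$$\hat{\mathfrak g}=\mathfrak g[x^{\pm1}]\oplus\mathbb CK\oplus\mathbb Cd=\hat{\mathfrak n}_-\oplus\hat{\mathfrak h}\oplus\hat{\mathfrak n}_+.$$
We identify $\hat{\mathfrak h}$ with its dual. The simple roots are $\alpha_0,\dots,\alpha_\ell$, and $(\rho,\alpha_i)=(\alpha_i,\alpha_i)/2$. Call $\chi\in\hat{\mathfrak h}$ *regular* if $(\beta,\chi)\ne0$ for all $\beta\neq 0$ in the root lattice.

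Fix distinct points $z_1,\dots,z_N$ and weights $\lambda_1,\dots,\lambda_N,\chi$. Let $W=\bigotimes M(\lambda_i)$. Its subspace of weight $\sum\lambda_i-\beta$ is denoted $W_\beta$ and has *depth* $\operatorname{ht}\beta$. The quadratic Hamiltonians are
$$H_i=\chi^{(i)}+\sum_{j\ne i}\frac{\Omega^{(ij)}}{z_i-z_j}.$$
For $\beta=\sum_{j=1}^m\alpha_{c(j)}$ and $w=(w_1,\dots,w_m)$, put
$$u_w(z)=\chi+\sum_i\frac{\lambda_i}{z-z_i}-\sum_j\frac{\alpha_{c(j)}}{z-w_j}.$$

**3.2.** Following [SV], we also allow an arbitrary nondegenerate symmetric form on $\hat{\mathfrak h}$. Let $\tilde{\mathfrak n}$ be the free Lie algebra on $f_0,\dots,f_\ell$. Let $\tilde M(\lambda)$ be the free $U\tilde{\mathfrak n}$-module on a vector $v$ of weight $\lambda$, and let $\tilde W=\bigotimes\tilde M(\lambda_i)$. Define $\psi:\tilde M(\lambda)\to\tilde{\mathfrak n}\otimes\tilde M(\lambda)$ by
$$\psi(v)=0,\qquad \psi(f_i\mathbf m)=(\operatorname{ad}f_i\otimes1+1\otimes f_i)\psi(\mathbf m)+(\alpha_i,\operatorname{wt}\mathbf m)\,f_i\otimes \mathbf m .$$
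Define $\Omega(\mathbf m\otimes\mathbf m')$ as $(\operatorname{wt}\mathbf m,\operatorname{wt}\mathbf m')\,\mathbf m\otimes\mathbf m'$ plus two terms. In each, $\psi$ is applied to one factor and the resulting element of $\tilde{\mathfrak n}$ acts on the other.

This operator is polynomial in the form and the weights. For the standard form it descends to the Casimir operator on highest weight modules. Indeed, for dual bases $F_a,E_a$ of $\hat{\mathfrak n}_\mp$, the map $\mathbf m\mapsto\sum F_a\otimes E_a\mathbf m$ obeys the same recursion.

**3.3.** Suppose that the $w_j$ and $z_i$ are all distinct. The *Bethe equations* say that the regular part of $u_w$ at $w_j$ is orthogonal to $\alpha_{c(j)}$ at that point. The vector $\omega(w)\in\tilde W_\beta$ is the sum, over all distributions of $1,\dots,m$ into $N$ ordered lists, of tensor products in which the $i$-th list $(j_1,\dots,j_k)$ contributes
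$$\frac{f_{c(j_1)}\cdots f_{c(j_k)}v}{(w_{j_1}-w_{j_2})\cdots(w_{j_k}-z_i)}.$$
We use the following theorem of [SV], [RV]; see also the appendix of [LVY1].

(a) *If $w$ solves the Bethe equations, then $H_i\,\omega(w)=(\lambda_i,u_i)\,\omega(w)$, where $u_i$ is the value at $z_i$ of the regular part of $u_w$.*

It is usually stated for $\chi=0$. For general $\chi$, add points $y_1,\dots,y_m$ with weights $c_p\chi$, where $\sum c_p/(z-y_p)=1-\prod(z-w_j)/\prod(z-y_p)$. Project to the highest vectors at the new points and rescale the $y_p$ to infinity.

**3.4. Definition.** Add a point $z_0=z$ carrying $\tilde M(\varepsilon\nu)=\mathbb Cv\oplus\tilde M'$, where $\tilde M'$ is the part of positive depth. By 3.2, on each weight space,
$$H_0=\begin{pmatrix}\varepsilon A&\varepsilon B\\ C&\Gamma+O(\varepsilon)\end{pmatrix}\quad\text{on}\quad (v\otimes\tilde W)\oplus(\tilde M'\otimes\tilde W).$$
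Here $A,B$ are linear in $\nu$, while $C,\Gamma$ do not depend on $\nu$. The *Miura operator* $\mathbf u(z)\in\hat{\mathfrak h}\otimes\operatorname{End}\tilde W_\beta$ is defined by
$$(\nu,\mathbf u(z))=A-B\,\Gamma^{-1}C.$$
The formula is compatible with passing to quotients of the test module and of $\tilde W$. For the standard form we use it with Verma modules. We call the data *admissible* if $\det\Gamma(z)\not\equiv0$.

**3.5. Lemma.** *The data are admissible if $\chi$ is regular. If $\lambda_1$ is generic, they are admissible for all $\chi$ and all $z_i$.*

*Proof.* The operator $\Gamma(\infty)$ is diagonal, with entries $-(\beta',\chi)$ for $0<\beta'\le\beta$. This gives the first claim.

The residue of $\Gamma$ at $z_1$ is $\Omega^{(01)}$, which is affine in $\lambda_1$. Its linear part is triangular with respect to the depth in the test module, with diagonal entries $-(\beta',\lambda_1)$. So the residue is invertible for generic $\lambda_1$. ∎

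**3.6. Lemma.** *If $\chi$ is regular and $w$ solves the Bethe equations, then $\mathbf u(z)\,\omega(w)=u_w(z)\,\omega(w)$.*

*Proof.* Choose new points $y_p$ and numbers $c_p$ such that $(\zeta-z)^{-1}+\sum c_p(\zeta-y_p)^{-1}$ vanishes at all $\zeta=w_j$. Put the weight $\varepsilon\nu$ at $z$ and $\varepsilon c_p\nu$ at $y_p$. Then $w$ solves the enlarged Bethe equations for every $\varepsilon$.

The enlarged Bethe vector $v\otimes\omega'+\omega''$ does not depend on $\varepsilon$, and its $H_0$-eigenvalue is $\varepsilon(\nu,u_w(z))+O(\varepsilon^2)$. The leading terms of the eigenvalue equation are
$$C\omega'+\Gamma\omega''=0,\qquad A\omega'+B\omega''=(\nu,u_w(z))\,\omega'.$$
Eliminate $\omega''$ and pass to the trivial quotients of the modules $\tilde M(0)$ at the $y_p$. ∎

**3.7. Theorem.** *Let $\chi$ be regular.*

(a) *The components of $\mathbf u(z)$, for all $z$, commute with each other and with the $H_i$.*

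(b) $\displaystyle \tfrac12(\mathbf u,\mathbf u)-(\rho,\mathbf u')=\tfrac12(\chi,\chi)+\sum_i\Big(\frac{(\lambda_i,\lambda_i+2\rho)}{2(z-z_i)^2}+\frac{H_i}{z-z_i}\Big).$

(c) *Every joint eigenvalue of $\mathbf u$ on $W_\beta$ is $u_w$ for some $w\in\mathbb C^m$, with coincidences allowed.*

*Proof.* We work on $\tilde W_\beta$ and vary the form. First let all data be real, with $z_1<\dots<z_N$ and with all $(\alpha_i,\alpha_j)>0$, $(\alpha_j,\lambda_i)<0$, $(\alpha_j,\chi)>0$. The function
$$\prod_{j<k}|w_j-w_k|^{(\alpha_{c(j)},\alpha_{c(k)})}\prod_{i,j}|w_j-z_i|^{-(\alpha_{c(j)},\lambda_i)}\prod_je^{-(\alpha_{c(j)},\chi)w_j}$$
has a maximum in each chamber of the region $w_j>z_1$, and this maximum solves the Bethe equations. Up to permutations preserving $c$, the chambers correspond to $N$-tuples of words in the $f_i$. So we obtain $\dim\tilde W_\beta$ solutions with distinct $u_w$.

Each $\omega(w)$ is nonzero: if the $f_i$ are made to commute, it becomes $\prod_j\sum_if^{(i)}_{c(j)}/(w_j-z_i)$. By 3.6, these vectors form an eigenbasis. Hence (a) and (b) hold, and
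$$\mathbf u(z)=\chi+\sum_i\frac{\lambda_i}{z-z_i}-\sum_{c}\alpha_c\sum_{k\ge0}p_{c,k}\,z^{-k-1},$$
where the operators $p_{c,k}$ satisfy all polynomial relations among the power sums $\sum_{c(j)=c}w_j^k$.

The Laurent coefficients of $\mathbf u$ at infinity are rational in the data and have no poles at regular $\chi$. Our real data are Zariski dense. So these identities hold in general, and they imply (c). ∎

From now on the form is the standard one.

**3.8. Lemma.** *Let $\chi$ be regular, and replace $W$ by a tensor product of integrable highest weight modules. Let $n_i$ be the usual lift of the simple reflection $\mathsf s_i$. If $(\nu,\alpha_i)=0$, then*
$$n_i\,(\nu,\mathbf u_\chi(z))\,n_i^{-1}=(\nu,\mathbf u_{\mathsf s_i\chi}(z)).$$

*Proof.* Take the test module $M(\varepsilon\nu)/U(\hat{\mathfrak n}_-)f_iv$. By the Serre relations, it is integrable for the $i$-th $\mathfrak{sl}_2$. So $n_i$ acts on it, fixes $v$ and preserves the block decomposition. The diagonal action of $n_i$ conjugates $H_0$ for $\chi$ into $H_0$ for $\mathsf s_i\chi$. ∎

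# Chapter 2. Hypergeometric Hamiltonians

## §4. Opers and residues

**4.1.** Let ${}^L\hat{\mathfrak g}$ be the Langlands dual algebra. It has Cartan subalgebra $\hat{\mathfrak h}$ and generators $\check e_i,\check f_i$, with $[\check e_i,\check f_i]=\alpha_i$ and $[u,\check e_i]=(u,\alpha_i^\vee)\check e_i$. We work modulo its center. Put $p_{-1}=\sum\check f_i$. The positive part of its centralizer has a basis $p_r$, indexed by the exponents with multiplicity.

We use the following facts ([DS, §6], [LVY1, §3]). For an $\hat{\mathfrak h}$-valued function $u$, the connection $\partial+p_{-1}-u$ is gauge equivalent, under the pro-unipotent group generated by the $\check e_i$, to
$$\partial+p_{-1}-\frac{\varphi}{h^\vee}\rho+\sum_rv_r(u)\,p_r,\qquad\varphi=(u,K).$$
Given $r$, put $s=r/h^\vee$ and $D=\partial-s\varphi$.

(a) One can take $v_r$ to be a polynomial in the $(\partial^ju,\alpha_i)$, homogeneous of degree $r+1$ when $\partial^ju$ has degree $j+1$. We fix such a choice.

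(b) A rational gauge transformation between two such connections changes $v_r$ by $D$ of a rational function.

(c) At $\varphi=0$, the $v_r$ are the conserved densities of the modified KdV hierarchy. They are linearly independent modulo total derivatives.

We also need the following ([K, Ch. 14], [Ko]).

(d) The algebras $\hat{\mathfrak g}$ and ${}^L\hat{\mathfrak g}$ have the same exponents. The multiplicity of $r$ is that of the eigenvalue $e^{2\pi ir/h}$ of a Coxeter element on $\mathfrak h$, where $h$ is the Coxeter number of $\mathfrak g$. An eigenvector with eigenvalue $e^{2\pi i/h}$ lies on no root hyperplane.

**4.2.** Let $\tilde u=u-g\alpha_i$, with $g$ a rational function. A direct computation shows that $\frac12(u,u)-(\rho,u')$ is the same for $u$ and $\tilde u$ if and only if
$$g'=(u,\alpha_i^\vee)\,g-g^2. \tag{a}$$
The same equation says that $\exp(g\check e_i)$ takes the connection of $u$ to that of $\tilde u$. By 4.1(b), it then follows that
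$$v_r(\tilde u)-v_r(u)\in D\,\mathbb C(z). \tag{b}$$
This is the form that (1.2) takes on the dual side.

Put $P(z)=e^{(\chi,K)z}\prod(z-z_i)^{k_i}$, where $k_i=(\lambda_i,K)$. Then $\varphi=P'/P$ for every $u_w$.

**4.3. Theorem.** *For admissible data, the form $P^{-s}v_r(\mathbf u(z))\,dz$ on $W_\beta$ has zero residue at every point $p\in\mathbb C\setminus\{z_i\}$.*

*Proof.* First let the data be real, with $\chi$ regular and the $\lambda_i$ dominant integral. Consider the tensor product of integrable modules. The operator $H_0$ is symmetric for the contravariant form, and the two blocks are orthogonal. So $\mathbf u(z)$ is symmetric for real $z$. The form on integrable modules is positive definite [K, 11.7]. Hence $\mathbf u$ is diagonalizable, and it suffices to treat one eigenvalue $u$.

By 3.7(c), near $p$ we have $u=-\beta'/(z-p)+{}$holomorphic, where $\beta'$ is a sum of simple roots. We use induction on $\operatorname{ht}\beta'$, for all regular $\chi$ and all weight spaces at once. The case $\beta'=0$ is clear. Otherwise 3.7(b) gives $(\beta',\beta')=2(\rho,\beta')>0$, so $n=(\beta',\alpha_i^\vee)\ge1$ for some $i$.

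By 3.8, the commutative algebras generated by $\mathbf u_\chi$ and by $n_i^{-1}\mathbf u_{\mathsf s_i\chi}n_i$ share the components orthogonal to $\alpha_i$. They also share the $H_j$. So the second operator has an eigenvalue $\tilde u=u-g\alpha_i$ satisfying 4.2(a). Here $g\neq0$, since $\mathsf s_i\chi\ne\chi$. By 3.7(c), $g$ has at most a simple pole at $p$.

Dividing 4.2(a) by $g$ and taking residues gives
$$\operatorname{ord}_pg=-n-\operatorname{res}_pg .$$
So $g$ has a pole, $\operatorname{res}_pg=1-n$, and $n\ge2$. Thus $\tilde u$ has residue $-(\beta'-(n-1)\alpha_i)$, of smaller height. The induction hypothesis and 4.2(b) prove the claim for $u$.

For sufficiently dominant $\lambda_i$, the integrable and Verma weight spaces coincide. Such data are Zariski dense, and the residues divided by $P(p)^{-s}$ are algebraic functions of the data. So the theorem holds for generic data. It follows for all admissible data by continuity of the integral over a small circle around $p$. ∎

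**4.4.** A *twisted cycle* is a cycle in $\mathbb C\setminus\{z_i\}$ with coefficients in the branches of $P^{-s}$, for example a Pochhammer contour. By 4.3, such a cycle $\gamma$ can be moved freely across the poles of $\mathbf u$ other than the $z_i$. Together with 3.5, this gives:

(a) *If $\lambda_1$ is generic, then $\int_\gamma P^{-s}v_r(\mathbf u)\,dz$ is an entire function of $\chi$.*

## §5. Polynomial densities

**5.1.** Let $\hat{\mathfrak g}'=[\hat{\mathfrak g},\hat{\mathfrak g}]$ and $\mathcal U=U(\hat{\mathfrak g}'\otimes t\mathbb C[t])$. An element $Y\in\mathcal U$ gives an operator $Y(z)$ on $W$ by
$$Xt^j\mapsto\sum_iX^{(i)}(z-z_i)^{-j}.$$
Let $\partial$ be the derivation $Xt^j\mapsto-jXt^{j+1}$, and put $\varphi=Kt$, $D=\partial-s\varphi$. Let $\tau_\chi$ be the automorphism that adds $(\chi,X)$ to $Xt$ and fixes $Xt^j$ for $j>1$.

Let $I_b$ be the left ideal generated by the elements of $U(\hat{\mathfrak n}_+\otimes t\mathbb C[t])$ of height $>b$. A *density* is an element of $\varprojlim\mathcal U/I_b$ of $\hat{\mathfrak h}$-weight zero and bounded $t$-degree. Polynomials in the $Kt^j$ are called *scalars*. For a density $S$, put
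$$Q^\gamma(S)=\int_\gamma P^{-s}(\tau_\chi S)(z)\,dz .$$
The class of $S$ modulo $I_0$ is a polynomial in the Cartan generators. Through $Xt\mapsto(u,X)$, we regard it as a differential polynomial $\operatorname{HC}(S)$ in $u$.

(a) *An element of $\mathcal U/I_b$ is zero if it kills all vectors of depth $\le b$, for all $N$ and generic $z,z_i,\lambda_i$.*

This follows from the PBW theorem, the independence of power sums for large $N$, and the irreducibility of generic Verma modules.

**5.2. Theorem.** *For each $v_r$ there is a density $S_r$ of $t$-degree $r+1$, with $\operatorname{HC}(S_r)=v_r$, such that*
$$Q^\gamma(S_r)=\int_\gamma P^{-s}v_r(\mathbf u(z))\,dz$$
*for all $N,z_i,\lambda_i,\gamma$ and all regular $\chi$.*

The proof occupies 5.3–5.6.

**5.3.** Fix $b$. The space $\mathcal U/I_b$ has the basis $\operatorname{sym}(\mathbf f)\operatorname{sym}(\mathbf e)\,\mathbf h$. Here $\mathbf f,\mathbf e,\mathbf h$ are commutative monomials in the negative, positive and Cartan generators, and $\operatorname{ht}\mathbf e\le b$. We use the $\ell^1$-norm in this basis. On a given weight space the number of root generators is bounded. Hence left multiplication by $Xt^j$ is bounded there, uniformly in $j$.

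Choose an open convex cone $\Sigma$ in which $|(\beta,\chi)|\ge c|\chi|$ for all $\beta>0$ of height $\le b$. Only the $\nu$ of level zero enter $v_r$, and for them the blocks of $H_0$ have entries in $\mathcal U$. Expand $\Gamma^{-1}$ as a geometric series around $\Gamma(\infty)$. On vectors of depth $\le b$, we get
$$v_r(\mathbf u(z))=\sum_{n\ge0}Y_n(z),\qquad \|Y_n\|\le C^{n+1}|\chi|^{r+1-n}\quad(\chi\in\Sigma).$$
Here $Y_n\in\mathcal U/I_b$ has weight zero and $t$-degree $n$. It is rational in $\chi$ and homogeneous of degree $r+1-n$. The series converges uniformly on any compact set of $z$ avoiding the $z_i$, once $\chi\in\Sigma$ is large.

**5.4.** Put $D_\chi=D-s(\chi,K)$. In this subsection we treat basis elements as commutative monomials. For a vector $F_a$ of the root basis of $\hat{\mathfrak n}_-$, put
$$\mathcal E_a(Y)=\sum_{j\ge0}\frac{D_\chi^j}{j!}\,\frac{\partial Y}{\partial(F_at^{j+1})}.$$

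(a) Put $M(0)=\bigoplus_k\operatorname{sym}(S^k\hat{\mathfrak n}_-)v$ at an extra point $z_0$. The matrix element from $v$ to $F_av$ of $P(z_0)^s\operatorname{res}_{z_0}P^{-s}Y(z)\,dz$ is $\mathcal E_a(Y)(z_0)$. This holds because $\operatorname{sym}$ respects coproducts.

(b) Let $Y$ be a monomial of weight zero. Put $Y^\flat=Y$ if $\mathbf e=1$, and otherwise
$$Y^\flat=\frac1{\operatorname{ht}\mathbf e}\sum_a|\operatorname{ht}F_a|\;(F_at)\,\mathcal E_a(Y).$$
Euler's identity and integration by parts give $Y^\flat\equiv Y$ modulo the image of $D_\chi$. We extend $\flat$ linearly.

(c) In $t$-degree $n$, the operator $D$ has norm at most $n+|s|$. So $D_\chi^j/j!$ has norm at most $Ce^{|s(\chi,K)|}2^{n+j}$. Therefore
$$X_a(\chi)=\sum_n\mathcal E_a(Y_n)$$
converges geometrically for large $\chi\in\Sigma$, with ratio $O(|\chi|^{-1})$.

**5.5. Lemma.** *$X_a$ is a polynomial in $\chi$, homogeneous of total degree $r$ in $\chi$ and $t$.*

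*Proof.* Take the situation of 5.4(a), with $\lambda_1$ generic. The operator $P(z_0)^s\operatorname{res}_{z_0}P^{-s}v_r(\mathbf u)\,dz$ is rational in $\chi$ and in the $(z_0-z_i)^{-1}$. It is entire in $\chi$ by 4.4(a), so it is polynomial in $\chi$.

Let $|z_i-z_0|\ge2$. By 4.3, the residue can be computed on the circle $|z-z_0|=1$, where the series 5.3 converges for large $\chi\in\Sigma$. So its matrix element is $X_a(\chi)(z_0)$.

Separate the homogeneous components in the $(z_0-z_i)^{-1}$ and apply 5.1(a). We find that the component of $X_a$ of $t$-degree $k$, which lies in a finite-dimensional space, is polynomial in $\chi$. It is homogeneous of degree $r-k$, so it vanishes for $k>r$. ∎

**5.6. Proof of Theorem 5.2.** By 5.5, $S(\chi)=\sum_nY_n^\flat$ is a polynomial of total degree $r+1$. Its Cartan part is $\tau_\chi v_r$, since the entries of the block $C$ lie in $I_0$. These polynomials are compatible as $b$ grows. Put $S_r=S(0)$.

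The Hamiltonian $H_0$ involves $\chi$ only through the sums $Xt+(\chi,X)$. So $\sum Y_n$ is killed by the difference between a derivative in $\chi$ and the corresponding derivative in the Cartan generators $Xt$. This difference commutes with $D_\chi$ and with $\flat$. Hence $S(\chi)=\tau_\chi S_r$.

Given $\gamma$, add a point of generic weight outside a disc containing $\gamma$. For large $\chi\in\Sigma$, termwise integration and 5.4(b) give the required equality. Both sides are entire in $\chi$, so it holds for all $\chi$. For regular $\chi$, let the extra weight tend to $0$ and pass to the trivial quotient. ∎

**5.7. Corollary.** *For every $\chi$, the operators $Q^\gamma(S_r)$, for all $r$ and $\gamma$, commute with each other and with the $H_i$.*

*Proof.* For regular $\chi$, use 3.7(a). The general case follows by continuity. ∎

# Chapter 3. Conserved densities

In this chapter $s$ is any complex number. A density $S$ is *conserved* if $Q^\gamma(S)$ commutes with the $H_i$ for $\chi=0$, all $N,z_i,\gamma$, and all weights with $k_i\ne-h^\vee$. Let $Z_s$ be the space of conserved densities modulo scalars and the image of $D$.

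## §6. Symbols

**6.1.** We adjoin a test copy of the loop algebra, of level zero. Put $\mathcal O=\mathbb C\mathsf e\oplus t\mathbb C[t]$, with $\mathsf e^2=\mathsf e$ and $\mathsf et=0$. The *generators* are now a basis of $\mathfrak g\otimes\mathcal O[x^{\pm1}]$. They have *degree* one, and scalars have degree zero.

A *symbol* is a formal sum of commutative monomials of $\hat{\mathfrak h}$-weight zero, with bounded degree and $t$-degree. The map $\sigma$ symmetrizes the negative and the nonnegative modes separately, and puts the negative ones on the left. It identifies the symbols without $\mathsf e$ with the densities.

Let $\langle\,\cdot\,\rangle$ denote the constant term in $x$, and put $\theta=x\partial_x$. Symbols are functions of independent $\mathfrak g$-valued Laurent polynomials $y,J,\partial J,\partial^2J,\dots$, by the rule
$$Xx^n\mathsf e=\langle x^n(X,y)\rangle,\qquad \partial^j(Xx^nt)=\langle x^n(X,\partial^jJ)\rangle .$$
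A *differential polynomial* is a polynomial in the $\theta^iy$ and $\theta^i\partial^jJ$ over the scalars. A symbol is *local* if it equals $\langle f\rangle$ for a differential polynomial $f$.

**6.2.** Let $\mathcal V$ be the vacuum vertex algebra generated by these currents over the scalars, with translation operator $T$. Write $\varsigma_{[0]}$ for the zero mode of $\varsigma\in\mathcal V$ on the cylinder ([Z, §4], [LVY2, §3]). These modes span the same space as the usual modes of degree zero, and
$$[\varsigma_{[0]},\varsigma'_{[0]}]=(\varsigma_{(0)}\varsigma')_{[0]},\qquad(T\varsigma)_{[0]}=0 .$$
The top part of the symbol of $\varsigma_{[0]}$ is $\langle f\rangle$, where $f$ is the top part of $\varsigma$ with $T$ replaced by $\theta$. In positive degree, $\langle f\rangle=0$ only if $f$ is a $\theta$-derivative. So the kernel of $\varsigma\mapsto\varsigma_{[0]}$ is $T\mathcal V$.

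(a) *The map $\sigma$ identifies the local symbols with the zero modes of the states of $\mathfrak h$-weight zero.*

Indeed, let $A(x)$ be a linear combination of currents and their $\theta$-derivatives. Then $\sigma(A^k)=\sum\binom kjA_{<0}^jA_{\ge0}^{k-j}$ is its normally ordered power. Polarization gives one inclusion, and induction on the degree gives the other.

**6.3.** For a symbol $F$ without $\mathsf e$, put
$$E(F)=\sum_j(-D)^j\frac{\delta F}{\delta(\partial^jJ)(x)},\qquad F^\sharp=\operatorname{res}_{\zeta=0}\Big(\frac{P(z+\zeta)}{P(z)}\Big)^{-s}F\big(J(z+\zeta)+y/\zeta\big)\,d\zeta .$$
In $F^\sharp$, both $J$ and $\varphi$ are replaced by their Taylor series, and $\partial$ becomes $\partial_\zeta$.

Both operations kill the image of $D$. If $F$ is homogeneous of degree $k$, then $kF\equiv\langle(J,E(F))\rangle$ modulo $D$. Also,
$$F^\sharp=\langle(y,E(F))\rangle+O(y^2).$$

The substitution defining $F^\sharp$ is a Lie algebra homomorphism that preserves mode numbers, so it commutes with $\sigma$. Hence $\sigma F^\sharp$ is, up to a factor, $Q^\gamma(\sigma F)$ for a small circle around a test point of level zero. The Hamiltonian at that point is $H+\varphi\,d^{(0)}$, where $H=\langle(y,J)\rangle$. Define the *anomaly*
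$$\mathcal A(F)=\sigma^{-1}\big[\sigma H+\varphi\,d^{(0)},\ \sigma F^\sharp\big].$$

(a) *If $\sigma F$ is conserved, then $\mathcal A(F)=0$.* This follows as in 5.1(a), since generic Verma modules of level zero are irreducible.

(b) *The map $\mathcal A$ kills the image of $D$ and preserves the $t$-degree. It takes zero modes of states of conformal weight $\Delta$ to zero modes of states of weight $\Delta+1$.* This follows from 6.2, since $d^{(0)}$ acts as minus the translation of the test currents.

## §7. The anomaly equation

**7.1.** Let $\{\,,\}$ be the Poisson bracket of symbols without its central term, and let $\{\,,\}_K$ be that term. Fix a point at which $y$ and all $\partial^jJ$ are $\mathfrak h$-valued. Let $\mathfrak m=\bigoplus_\alpha X_\alpha\otimes\mathcal O[x^{\pm1}]$, the sum over all roots of $\mathfrak g$, with $(X_\alpha,X_{-\alpha})=1$. Let $\Pi$ be the projection onto the nonnegative modes.

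The differential of a symbol $f$ at our point lies in the abelian algebra $\mathfrak h\otimes\mathcal O[x^{\pm1}]$. Hence the bracket $\{\,,\}$ of any two symbols vanishes there. The derivation $\{f,\cdot\}$ has linearization $\mu_f+q_f$ on $\mathfrak m$, where
$$\mu_f(Y)=[df,Y],\qquad q_f(Y)=\sum_{X,X'}\big(\partial_X\partial_{X'}f\cdot[X',Y]\big)\,X .$$
Here $X,X'$ run over the generators in $\mathfrak m$, and the coefficients are evaluated at our point.

**Lemma.** *Let $f,g$ be monomial symbols. At our point, the part of $\sigma^{-1}[\sigma f,\sigma g]$ of degree $\deg f+\deg g-2$ equals*
$$\{f,g\}_K-\tfrac12\operatorname{Tr}_{\mathfrak m}\big([\Pi,\mu_f]\,q_g+[\Pi,q_f](\mu_g+q_g)\big).$$

*Proof.* We have $\sigma f=\operatorname{sym}(f+\Lambda f+\cdots)$, where $\Lambda=\frac12\sum[X,Y]\partial_X\partial_Y$, summed over negative modes $X$ and nonnegative modes $Y$. For full symmetrization, the second order term of the product is symmetric and drops out of commutators. So the required part is
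$$\{f,g\}_K+\{\Lambda f,g\}+\{f,\Lambda g\}-\Lambda\{f,g\}.$$
The two middle terms vanish at our point. For a polynomial symbol $k$, we have $\Lambda k=\frac12\operatorname{Tr}(\Pi q_k)$ there, because the terms with two nonnegative modes cancel by antisymmetry.

Linearization respects brackets, $d\{f,g\}=0$ at our point, and $[\mu_f,\mu_g]=0$. Hence $q_{\{f,g\}}=[\mu_f,q_g]+[q_f,\mu_g+q_g]$. Finally, $\operatorname{Tr}(\Pi[U,U'])=\operatorname{Tr}([\Pi,U]U')$ when $U$ or $U'$ has finite rank. ∎

**7.2. Proposition.** *Let $F$ be a symbol without $\mathsf e$, with top part $F_k$ of degree $k\ge1$. Put $E=E(F_k)$, and let $\bar E$ be its restriction to $\mathfrak h$-valued $J=a$. For $\xi,\eta\in\mathfrak h$, put*
$$\mathsf C(\xi)\eta=\sum_{\alpha>0}\frac{\alpha(\xi)\alpha(\eta)}{\alpha(a)}\,\alpha ,$$
*and consider the expressions*
$$[J,E], \tag{a}$$
$$(\varphi-\mathsf C(\partial a))\,\theta\bar E+\mathsf C(\theta a)\,D\bar E. \tag{b}$$
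*If $\mathcal A(F)=0$, both vanish. If $\mathcal A(F)$ is local, then* (a) *is a differential polynomial, and so is* (b) *after multiplication by a power of $\prod\alpha(a)$.*

*Proof.* The part of $\mathcal A(F)$ of degree $k+1$ is $\{H,F_k^\sharp\}$. Its term linear in $y$ is $\langle(y,[J,E])\rangle$. This proves the claims about (a).

Now take the part of degree $k$, at an $\mathfrak h$-valued point and to first order in $y$. We may assume that no $\alpha(a(x))$ vanishes on $|x|=1$, and read $\langle\,\cdot\,\rangle$ as the average over that circle. The bracket $\{H,F^\sharp_{k-1}\}$ vanishes, and $\{H,F_k^\sharp\}_K$ is $O(y^2)$. The operator $\varphi\,d^{(0)}$ contributes $\langle(y,\varphi\,\theta\bar E)\rangle$.

There remains the trace in 7.1 for $f=H$ and $g=F_k^\sharp$. Only finitely many pairs of monomials contribute to it. We use two elementary rules. If $U,U'$ are multiplications by matrix functions of $x$, then
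$$\operatorname{Tr}([\Pi,U]U')=\langle\operatorname{tr}(\theta U\cdot U')\rangle .$$
If instead $U'$ is a differential operator in $\theta$, the trace is the average of a differential expression in $U$ and the coefficients of $U'$. This is because $\sum_{0\le n<p}n^i$ is a polynomial in $p$.

Write $J=a+\sum J_\alpha X_\alpha$, and let $E_\alpha$ be the root components of $E$. To first order in the $J_\alpha$, the $\alpha$-component of (a) is $\alpha(a)E_\alpha-\alpha(\bar E)J_\alpha$. By Euler's identity, the part of $F_k$ quadratic in the $J_\alpha$ is therefore, modulo $D$,
$$\sum_{\alpha>0}\langle G_\alpha J_\alpha J_{-\alpha}\rangle+\mathcal R,\qquad G_\alpha=\frac{\alpha(\bar E)}{\alpha(a)}.$$
The remainder $\mathcal R$ is zero in the first case. In the second, it is local with denominators $\alpha(a)$.

On the summand of $\mathfrak m$ belonging to $\alpha$, the operator $\mu_H$ is multiplication by $\alpha(a)\mathsf e+\alpha(y)t$. The operator $q_H$ is $\mathbb C[x^{\pm1}]$-linear and exchanges the $\mathsf e$-part with the $t$-part, and
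$$q_H(\mathsf e)=-\alpha(y)\,t,\qquad q_H(t)=\alpha(\partial a)\,\mathsf e .$$
Since $\mu_g$ preserves both parts, it contributes nothing. The $t$-to-$t$ blocks of $\mu_H$ and $q_g$ are both $O(y)$. Each remaining term has an explicit factor $\alpha(y)$. So only the Hessian of $g$ at $y=0$ matters.

By the second rule, the contribution of $\mathcal R$ is local with denominators. The rest of that Hessian is
$$\sum_{\alpha>0}\langle DG_\alpha\,y_\alpha y_{-\alpha}+G_\alpha(y_\alpha J_{-\alpha}+y_{-\alpha}J_\alpha)\rangle .$$
To the required order, it gives
$$q_g(\mathsf e)=-\alpha(y)(DG_\alpha\,\mathsf e+G_\alpha t),\qquad q_g(t)=G_\alpha\,\alpha(\partial a)\,\mathsf e .$$
By the first rule, the trace on our summand is
$$-\big\langle\alpha(\theta a)\alpha(y)DG_\alpha+\alpha(\theta\partial a)\alpha(y)G_\alpha+\alpha(\theta y)\alpha(\partial a)G_\alpha\big\rangle .$$
After integration by parts, this equals
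$$\Big\langle\frac{\alpha(y)}{\alpha(a)}\big(\alpha(\partial a)\,\alpha(\theta\bar E)-\alpha(\theta a)\,\alpha(D\bar E)\big)\Big\rangle .$$
Multiply by $-\frac12$, sum over all roots, and add $\langle(y,\varphi\,\theta\bar E)\rangle$. The result is the pairing of $y$ with (b). ∎

**7.3.** Let $Z(x)$ be a component of a variational derivative of a symbol. Call a kernel $Y(x,x')$ *diagonal* if it is killed by a power of $x-x'$.

(a) *$Z$ is a differential polynomial if and only if all the kernels $\delta Z(x)/\delta(\partial^jJ)(x')$ are diagonal.*

Indeed, multiplication by $x-x'$ acts on the coefficients of $Z$ as a difference operator in one mode number. So both conditions say that these coefficients are polynomial in the mode numbers.

(b) *Let $Y$ be one of these kernels, and $\Theta\neq0$ a differential polynomial. If $\Theta(x)Y$ is diagonal, so is $Y$.*

Indeed, at any point each $x'$-coefficient of $(x-x')^nY$ is a Laurent polynomial in $x$, since the total mode number is fixed. So $\Theta$ can be cancelled.

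**7.4. Theorem.** *If $\mathcal A(F)$ is local, then $F$ is local modulo $D$. If $\mathcal A(F)=0$ and $\bar E=0$, then $F_k$ lies in the image of $D$.*

*Proof.* Put $Y_j=\delta\bar E(x)/\delta(\partial^ja)(x')$. Suppose that some $Y_j$ is not diagonal, and take the largest such $j$. Clear the denominators in 7.2(b) and apply $\delta/\delta(\partial^{j+1}a)(x')$.

The variations of the coefficients are diagonal. The term $\theta\bar E$ gives $\theta Y_{j+1}$, and $D\bar E$ gives $DY_{j+1}+Y_j$. So $\mathsf C(\theta a)Y_j$, with denominators cleared, is diagonal. But $\det\mathsf C(\theta a)\not\equiv0$, because $\mathsf C(a)=h^\vee$. Multiplying by the adjugate matrix, we contradict 7.3(b). Hence $\bar E$ is a differential polynomial.

Let $F_k^{(p)}$ be the part of $F_k$ of degree $p$ in the $J_\alpha$. Then $kF_k^{(0)}\equiv\langle(a,\bar E)\rangle$ is local modulo $D$. Suppose that the $F_k^{(p')}$ with $p'<p$ are local modulo $D$. In 7.2(a), the terms of degree $p-1$ in the $J_\alpha$ express $\alpha(a)E_\alpha(F_k^{(p)})$ through those parts and a differential polynomial. By 7.3, $E_\alpha(F_k^{(p)})$ is a differential polynomial. Hence
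$$pF_k^{(p)}\equiv\sum_\alpha\langle J_{-\alpha}E_\alpha(F_k^{(p)})\rangle$$
is local modulo $D$. The same induction proves the second assertion.

Subtracting a local symbol and a $D$-exact one now lowers the degree of $F$, and $\mathcal A(F)$ stays local by 6.3(b). Induction on $k$ completes the proof. ∎

**7.5. Theorem.** *The space $Z_s$ is zero unless $r=sh^\vee$ is an exponent, and its dimension is at most the multiplicity of $r$. Every nonzero class is represented by $\varsigma_{[0]}$, where $\varsigma$ has conformal weight and $t$-degree $r+1$. The top part of $\varsigma$ is a nonzero invariant polynomial $f(J)$ of degree $r+1$.*

*Proof.* By 7.4 and 6.2(a), a solution of $\mathcal A(F)=0$ is a zero mode $\varsigma_{[0]}$ modulo $D$. By 6.3(b), we may treat separately the components of $\varsigma$ of each conformal weight $\Delta$ and each $t$-degree.

Suppose that such a component is not a scalar modulo $D$ and $T$. Choose a homogeneous representative of least degree $k$. Then $\bar E\ne0$. Otherwise, by 7.4, integration by parts would write $F_k$ as $D$ of a local symbol of the same weight, and we could lower $k$.

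The expression 7.2(b) vanishes. Suppose that $\bar E$ has total order $n\ge1$ in the derivatives $\theta^i\partial^ja$. The terms of order $n+1$ give, for indeterminates $p,q$,
$$\big((\varphi-\mathsf C(\partial a))\,p+\mathsf C(\theta a)\,q\big)\sum_{i+j=n}\frac{\partial\bar E}{\partial(\theta^i\partial^ja)}\,p^iq^j=0 .$$
The first factor has nonzero determinant, so the sum vanishes, a contradiction. Thus $\bar E$ is a polynomial in $a$ of degree $k-1$ over the scalars, and $\Delta=k$.

Let $\partial'$ be $\partial$ acting on the scalar coefficients only. Putting $\partial a=0$ and $\theta a=\xi$ in 7.2(b), we get
$$\varphi\,\partial_\xi\bar E+\mathsf C(\xi)(\partial'\bar E-s\varphi\bar E)=0 .$$
For $\xi=a$, this reads $h^\vee\partial'\bar E=(sh^\vee+1-k)\varphi\bar E$. Looking at the highest derivative of $\varphi$, we see that $\bar E$ has constant coefficients. Hence $k=r+1$ and
$$\partial_\xi\bar E=s\,\mathsf C(\xi)\bar E. \tag{a}$$
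The degree, the $t$-degree and the conformal weight are now all equal. So $F_k=\langle f(J)\rangle$ for a polynomial $f$ on $\mathfrak g$, and $f$ is invariant by 7.2(a). In $t$-degree $r+1$, a $D$-exact symbol has degree at most $r$. So the class determines $f$, and $f=0$ only for the zero class.

Let $\mathsf c$ be a Coxeter element, and let $a_0\neq0$ satisfy $\mathsf ca_0=e^{2\pi i/h}a_0$. By 4.1(d), the system (a) is nonsingular at $a_0$. So $\bar E=\nabla f|_{\mathfrak h}$, and hence $f$, is determined by $\bar E(a_0)$. By invariance and homogeneity,
$$\mathsf c\,\bar E(a_0)=e^{2\pi ir/h}\bar E(a_0).$$
The bound on the dimension follows from 4.1(d). ∎

# Chapter 4. Duality

## §8. Main theorems

**8.1. Theorem.** *Let $s\in\mathbb C$ and $r=sh^\vee$. If $r$ is not an exponent, then $Z_s=0$. If it is, then $\operatorname{HC}$ maps $Z_s$ isomorphically onto the span of the densities $v_r$ of ${}^L\hat{\mathfrak g}$, taken modulo scalars and $D$. The $S_r$ form a basis of $Z_s$. Modulo $D$, each $S_r$ is a scalar plus the zero mode of a state of conformal weight $r+1$.*

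*Proof.* The $S_r$ are conserved by 5.7, and $\operatorname{HC}(S_r)=v_r$. Setting $\varphi=0$ and using 4.1(c), we see that the $v_r$ are independent modulo scalars and $D$. Now apply 7.5. ∎

**8.2. Theorem.** *Let $z_1,\dots,z_N$ be distinct, and let $\lambda_1,\dots,\lambda_N,\chi$ be arbitrary. Consider the commuting operators $Q^\gamma_r=Q^\gamma(S_r)$ on a tensor product of modules with highest weights $\lambda_i$, in the subspace of weight $\sum\lambda_i-\sum_{j=1}^m\alpha_{c(j)}$.*

(a) *If $w$ solves the Bethe equations, then for all $r$ and $\gamma$,*
$$Q_r^\gamma\,\omega(w)=\Big(\int_\gamma P^{-r/h^\vee}v_r(u_w)\,dz\Big)\,\omega(w).$$

(b) *Every joint eigenvalue of the $Q^\gamma_r$ is given by the same integrals, for some $w\in(\mathbb C\cup\{\infty\})^m$ independent of $r$ and $\gamma$. Terms with $w_j=\infty$ are omitted from $u_w$. Near each point of $\mathbb C\setminus\{z_i\}$, the connection $\partial+p_{-1}-u_w$ is gauge equivalent to a holomorphic one.*

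*Proof.* It suffices to treat Verma modules. For regular $\chi$, part (a) follows from 5.2 and 3.6.

For general $\chi$, choose a regular $\eta$ and points $y_1,\dots,y_m$ outside a disc containing $\gamma$. Write
$$\frac{\prod(z-w_j)}{\prod(z-y_p)}=1+\sum_p\frac{c_p}{z-y_p}.$$
Replace $\chi$ by $\chi+\varepsilon\eta$, and put the weights $\varepsilon c_p\eta$ at the $y_p$. Then $w$ remains a solution, and $\chi+\varepsilon\eta$ is regular for all but countably many $\varepsilon$. Let $\varepsilon\to0$ and pass to the trivial quotients at the $y_p$. This proves (a).

For (b), take regular $\chi_n\to\chi$, and triangularize $\mathbf u_{\chi_n}$ in bases orthonormal for a fixed Hermitian form. By 3.7(c), the diagonal entries have the form $u_w$. Pass to a subsequence along which the bases converge and the points $w$ converge in $(\mathbb P^1)^m$.

By 4.3, the integrals over small circles around points of $\mathbb C\setminus\{z_i\}$ vanish, and so they vanish in the limit. We may therefore move $\gamma$ off the limit points. By 5.2, all the $Q^\gamma_r$ are triangular in the limit basis, with the stated diagonal entries.

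Finally, the vanishing of the residue at $p$ means that $v_r(u_w)-Dg_r$ is holomorphic at $p$, for some meromorphic $g_r$. The gauge transformation $\exp(\sum g_rp_r)$ then removes the pole of the connection in 4.1. ∎

**8.3. Corollary.** *Let $\chi=0$ and $k_i\neq-h^\vee$. In the completed enveloping algebra at levels $k_i$, the $Q^\gamma_r$ commute with each other and with the diagonal $\hat{\mathfrak g}$. For each $X\in\hat{\mathfrak g}$, the density $S_r(z)$ satisfies* (1.2) *with a rational function $S_r(X;z)$.*

*Proof.* Generic Verma modules of these levels are irreducible, so identities can be checked on them. The first claim is then 5.7.

Add a point $z_0$ of level zero and let $z_0\to\infty$. Then $z_0H_0\to\sum_i\Omega^{(0i)}$ and $Q_r^\gamma\to1\otimes Q_r^\gamma$. Taking weight components in the test module shows that $Q_r^\gamma$ commutes with the diagonal Chevalley generators.

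Hence all twisted periods of $[X,S_r(z)]\,dz$ vanish. By the duality between twisted homology and de Rham cohomology, this form is $D$-exact. ∎

**8.4. Remarks.** The cubic density of [LVY2] and the quartic density of [FY] are shown there to be conserved. By 8.1, they are multiples of $S_2$ and $S_3$ modulo scalars and $D$. So 8.2 describes their eigenvalues on all weight spaces.

We do not claim that the joint spectrum is simple, or that every oper as in 8.2(b) occurs in it. The non-local Hamiltonians of [FF2] are not treated here.
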